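# Register automata over arbitrary oligomorphic data, and a counterexample to the ascending chain conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that language inclusion for unambiguous register automata without guessing is decidable over every oligomorphic data domain with a decidable first-order theory. The same holds for boundedly ambiguous automata. The most general earlier results rely on a chain condition for permutation modules, which was conjectured to hold for all oligomorphic structures. We disprove this conjecture over every field, answering a 1991 question of Camina and Evans. Over the same counterexample, equivalence of weighted orbit-finite automata is undecidable. Finally, we show that the decidability theorem fails if guessing is allowed.

## 1. Introduction

D'Antoni, Ferreira, Sammartino and Silva [1] introduced symbolic register automata to combine registers with rich data theories. They decide inclusion and equivalence for deterministic automata that compare stored values by equality, and they ask about other comparisons. Unrestricted nondeterminism is undecidable already for equality [2]. The underlying question is therefore: *over which data domains, and how far beyond determinism, can equivalence be decided?*

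The standard general setting is an *oligomorphic* structure $\mathbb A$: one whose automorphism group has finitely many orbits on each $\mathbb A^n$. For countable structures this is ω-categoricity. We call $\mathbb A$ *effective* if it is oligomorphic and its first-order theory is decidable. Over effective structures, emptiness and deterministic equivalence are well known to be decidable.

### Previous results

For unambiguous automata with equality tests and no guessing, inclusion was proved decidable by Mottet and Quaas [3], with improvements in [4, 5]. Bojańczyk, Fijalkow, Klin and Moerman [6] gave exponential-time equivalence algorithms over $(\mathbb N,=)$ and $(\mathbb Q,<)$, both for weighted automata and for unambiguous automata with guessing. They left other data domains open.

Their method uses the vector space $\mathbb F\mathbb A^n$ with basis $\mathbb A^n$ over a field $\mathbb F$. It needs ascending chains of $\operatorname{Aut}(\mathbb A)$-invariant subspaces to stabilize. They proved the stronger *finite length property*, that such chains have bounded length.

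Yang, Bojańczyk and Klin [7] extended finite length to two further families:

- in characteristic zero, structures approximated by finite substructures with few orbits;
- over all fields, free amalgamation limits in finite signatures of arity at most two, possibly with a generic order.

Two general questions remained.

1. Does $\mathbb F\mathbb A^n$ satisfy the ascending chain condition for every oligomorphic $\mathbb A$? This was asked by Camina and Evans [8], conjectured in [6], and listed as open in 2026 in [7] and [9].
2. Does every oligomorphic structure have the finite length property in characteristic zero [7]?

### New results

An automaton is *finitely branching* if it has finitely many initial states and finitely many successors for each state and letter. This is the non-guessing condition of [6]. It is *$k$-ambiguous* if every word has at most $k$ accepting runs, and *unambiguous* if $k=1$.

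**Theorem A.** Over every effective structure, $L(\mathcal A)\subseteq L(\mathcal B)$ is decidable, given a number $k$, an arbitrary automaton $\mathcal A$, and a finitely branching $k$-ambiguous automaton $\mathcal B$.

This covers boundedly ambiguous symbolic register automata, and their extension by order comparisons over $\mathbb Q$ with interval guards. It also covers domains such as the generic partial order and random hypergraphs, for which I know of no earlier result.

**Theorem B.** There is a countable effective structure $\mathbb M$, with finitely many unary and binary relations, such that for every field $\mathbb F$ the poset $(\mathcal P(\mathbb N),\subseteq)$ embeds in the poset of invariant subspaces of $\mathbb F\mathbb M$.

So both questions have negative answers, already for $n=1$. The failure also affects decidability.

**Theorem C.** Over the same $\mathbb M$ and every field, it is undecidable whether a finitely branching weighted automaton computes the zero function. This holds with one register and integer weights.

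**Theorem D.** There is a countable effective structure over which universality is undecidable for unambiguous two-register automata with guessing.

Thus neither hypothesis on $\mathcal B$ in Theorem A can be dropped. Nor can Theorem A be obtained by the usual reduction to weighted equivalence.

The construction of $\mathbb M$ adapts Hrushovski's predimension method with a control function; see [10, 11]. Lemma 7 uses the unique-neighbour argument familiar from expander codes [12]. Everything needed is proved below.

## 2. Definitions

An *orbit-finite set* over $\mathbb A$ is a finite disjoint union of definable subsets of powers of $\mathbb A$, possibly factored by a definable equivalence. Here "definable" means first-order definable without parameters. Constants may be included in the signature.

An *automaton* has an orbit-finite alphabet and state set, and definable sets of initial states, final states and transitions. It is given by the defining formulas. A state includes the register contents, and a run is a sequence of states. The automaton has *$r$ registers* if each state consists of a control location and at most $r$ elements of $\mathbb A$.

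In a *weighted automaton*, the initial states, final states and transitions are replaced by invariant weight functions into a field. As in [6], the nonzero initial and transition weights must be finitely branching. The value of a word is the sum, over its runs, of the products of the weights.

## 3. Inclusion is decidable

Fix an effective structure and automata $\mathcal A,\mathcal B$ over the same alphabet, with $\mathcal B$ finitely branching. A *counterexample* is a word in $L(\mathcal A)\setminus L(\mathcal B)$.

**Lemma 1 (shortcuts).** For every $m$ one can compute a number $\ell(m)$ with the following property. Suppose a word labels one path in $\mathcal A$ and at most $m$ given paths in $\mathcal B$. Then some word of length at most $\ell(m)$ labels paths with the same endpoints.

*Proof.* For $j\le m$, let $R_n$ be reachability in at most $n$ steps in the synchronous product $\mathcal A\times\mathcal B^j$. The $R_n$ form an increasing sequence of invariant subsets of a set with finitely many orbits. Hence $R_n=R_{n+1}$ for some $n$, and then $R_n$ is the whole reachability relation. The equality $R_n=R_{n+1}$ is a first-order sentence, so such an $n$ can be found. Take the maximum over $j\le m$. ∎

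### The unambiguous case

We treat this case first because it shows the idea and yields a complexity bound. Write $S(u)$ for the finite set of states of $\mathcal B$ reached on $u$ from initial states.

**Proposition 2.** Let $\mathcal B$ be unambiguous, and suppose there is no counterexample of length at most $\ell(1)$. Then a counterexample exists if and only if there are:

- a word $u$ of length $\ell(1)+1$ and a state $p$ of $\mathcal A$ reached on $u$;
- for each $x\in S(u)$, a word $u_x$ of length at most $\ell(1)$ and a state $y_x\ne x$, with $x,y_x\in S(u_x)$;
- a word $v$ accepted from $p$ and from every $y_x$.

*Proof.* Given these objects, $uv\in L(\mathcal A)$. No $x\in S(u)$ accepts $v$, since otherwise $u_xv$ would have two accepting runs. So $uv$ is a counterexample.

Conversely, let $uv$ be a shortest counterexample, with $|u|=\ell(1)+1$. Let $p$ be the state after $u$ in an accepting run of $\mathcal A$. For each $x\in S(u)$, Lemma 1 gives a word $u_x$ of length at most $\ell(1)$ reaching both $p$ and $x$. The word $u_xv$ lies in $L(\mathcal A)$ and is shorter than $uv$, so $\mathcal B$ accepts it through some $y_x\in S(u_x)$. Since $x$ does not accept $v$, we have $y_x\ne x$. ∎

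The condition on $v$ only requires certain paths to exist. So $v$ can be shortened by Lemma 1.

### Proof of Theorem A

There are finitely many orbits of state–letter pairs. Hence some $\beta\ge1$ bounds both the number of initial states of $\mathcal B$ and the number of successors of any state on any letter. Such a $\beta$ can be found by testing first-order sentences.

Put $z_0=n_0=0$, and for $i=1,\dots,k$ put
$$
n_i=n_{i-1}+\ell(z_{i-1}+k)+1,\qquad z_i=z_{i-1}+2^{\beta^{\,n_i+1}}.
$$
We show that a shortest counterexample has length at most $n_k+\ell(z_k)$. This suffices, because the existence of a counterexample of a given length is a first-order sentence.

Suppose a shortest counterexample $w$ is longer. Write
$$
w=u_1\cdots u_ku_{k+1},\qquad |u_i|=n_i-n_{i-1}\quad(i\le k).
$$
Fix an accepting run of $\mathcal A$ on $w$, with states $p_0,\dots,p_{k+1}$ at the boundaries of the factors.

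A *skeleton* is a sequence $s=(s_0,\dots,s_{k+1})$ of states of $\mathcal B$, with $s_0$ initial and $s_{k+1}$ final. We say that $s$ *fits $v$ at $i$* if $v$ labels a path from $s_{i-1}$ to $s_i$. Distinct skeletons that fit $v_i$ at $i$ for all $i$ give distinct accepting runs on $v_1\cdots v_{k+1}$.

An *$i$-stem* is a sequence $(s_0,\dots,s_i)$, with $s_0$ initial, that fits $u_j$ at $j$ for all $j\le i$. For $i\le k$ there are at most $\beta^{n_i+1}$ of them.

**Forward pass.** We construct sets $\varnothing=Z_0\subseteq\dots\subseteq Z_k$ of skeletons such that $|Z_i|\le z_i$ and every member of $Z_i$ fits $u_j$ at $j$ for all $j>i$.

Suppose $Z_{i-1}$ is given, and let $X$ be a set of at most $k$ $i$-stems. By Lemma 1 there is a word $u_i^X$ such that:

- it is shorter than $u_i$;
- it leads from $p_{i-1}$ to $p_i$ in $\mathcal A$;
- every member of $X\cup Z_{i-1}$ fits it at $i$.

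Replace $u_i$ by $u_i^X$ in $w$. The result is a shorter word of $L(\mathcal A)$, so $\mathcal B$ accepts it. Let $t^{i,X}$ be the skeleton of an accepting run. It fits $u_i^X$ at $i$, and $u_j$ at every $j\ne i$. Since $\mathcal B$ rejects $w$,
$$
t^{i,X}\text{ does not fit }u_i\text{ at }i.\tag{1}
$$
Let $Z_i$ consist of $Z_{i-1}$ and all the skeletons $t^{i,X}$.

**Backward pass.** For $i=k,k-1,\dots,0$ we find words $v_{i+1},\dots,v_{k+1}$ and a set $Y_i$ of $k-i+1$ skeletons such that:

- members of $Y_i$ fit $u_j$ at every $j\le i$;
- members of $Y_i\cup Z_i$ fit $v_j$ at every $j>i$.

For $i=k$, Lemma 1 gives a word $v_{k+1}$, shorter than $u_{k+1}$, that leads from $p_k$ to $p_{k+1}$ and that every member of $Z_k$ fits at $k+1$. By minimality of $w$, the automaton $\mathcal B$ accepts $u_1\cdots u_kv_{k+1}$. Let $Y_k$ consist of the skeleton of one accepting run.

Given $Y_i$ with $i\ge1$, let $X$ be the set of $i$-stems with which its members begin. Then $|X|\le k$. Put
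$$
v_i=u_i^X,\qquad Y_{i-1}=Y_i\cup\{t^{i,X}\}.
$$
By (1), $t^{i,X}\notin Y_i$. This skeleton fits $u_j$ at $j<i$ and $v_i$ at $i$. It also fits $v_j$ at $j>i$, because it belongs to $Z_i$. Members of $Y_i\cup Z_{i-1}$ fit $v_i$ at $i$ by the choice of $u_i^X$. So both conditions hold for $i-1$.

Finally, $Y_0$ gives $k+1$ accepting runs on $v_1\cdots v_{k+1}$. This contradicts $k$-ambiguity. ∎

### Two consequences

**Symbolic register automata.** The algorithm accesses the data domain only through its first-order theory. Two automata in the sense of [1] mention finitely many unary predicates and constants, and the domain with just these symbols is oligomorphic. Its theory is decidable using the test from [1, §4] of whether a Boolean combination of predicates has at least a given number of elements. These automata are finitely branching, so Theorem A applies to the $k$-ambiguous ones. It also applies over $(\mathbb Q,<)$ with finitely many rational constants.

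**Complexity.** Fix a finitely bounded homogeneous structure. This means that the signature is finite and relational, that isomorphisms between finite substructures extend to automorphisms, and that the finite substructures are described by finitely many forbidden ones. Consider ordinary register automata over it: guards are quantifier-free, registers start empty, and updates copy values from the registers or the input. Then *inclusion in an unambiguous automaton is in* EXPSPACE.

Indeed, the orbit count in Lemma 1 makes $\ell(1)$ at most exponential. In Proposition 2, $|S(u)|$ is also at most exponential, since registers contain only values from $u$. Guess the quantifier-free type either of a short counterexample, or of the exponentially many data values in $u,p,u_x,y_x$. Consistency and the required reachability conditions can be checked in exponential space. Then guess $v$ letter by letter, keeping only the type of the current tuple of states. Homogeneity makes this sound, and Savitch's theorem removes the nondeterminism.

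## 4. Building effective structures

Both counterexamples use the following standard form of Fraïssé's construction.

Let $\mathcal K$ be an isomorphism-closed class of finite structures in a finite relational signature, containing the empty structure. Let $\le$ be an isomorphism-invariant relation on $\mathcal K$ such that $A\le B$ implies that $A$ is an induced substructure of $B$. We read it as "$A$ is *closed* in $B$". Assume:

- **(K1)** The relation $\le$ is reflexive and transitive, and $\varnothing\le B$ for all $B$. If $A\le C$ and $A\subseteq B\le C$, then $A\le B$.
- **(K2)** If $A\le B$, $A\le C$ and $B\cap C=A$, then some $D\in\mathcal K$ satisfies $B\le D$ and $C\le D$.
- **(K3)** For some function $h$, every set of at most $n$ elements of any $B\in\mathcal K$ lies in some $A\le B$ with $|A|\le h(n)$.

In the union of a chain $M_0\le M_1\le\cdots$, call a finite set *closed* if it is closed in some $M_n$.

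**Lemma 3.** There is a chain in $\mathcal K$ whose union $M$ is oligomorphic and contains a closed copy of every member of $\mathcal K$. If $\mathcal K$ and $\le$ are decidable and $h$ is computable, then $M$ is effective.

*Proof.* Using (K2), handle countably many tasks in turn to obtain a chain with this *extension property*: if $A$ is closed in $M$ and $A\le B$, then $B$ embeds over $A$ onto a closed subset of $M$. Taking $A=\varnothing$ gives the closed copies.

An isomorphism between closed subsets of $M$ can be extended, by this property, to one whose domain is any sufficiently large $M_n$ and whose range is closed. The same holds for its inverse. By back-and-forth, it extends to an automorphism. By (K3), each $n$-tuple lies in a closed set of size at most $h(n)$. So there are finitely many orbits of $n$-tuples.

A pair $(A,\bar a)$, with $A\in\mathcal K$ and $\bar a$ in $A$, therefore specifies an orbit in $M$. We evaluate formulas on such pairs recursively. Atomic formulas and connectives are immediate. By (K1), (K3) and the extension property, $\exists y\,\psi$ holds at $(A,\bar a)$ exactly when $\psi$ holds at some $(B,\bar ab)$ with $A\le B$ and $|B|\le h(|A|+1)$. This is a finite search. ∎

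## 5. The structure $\mathbb M$

We build a structure with linearly ordered levels, in which each point has finitely many children on each higher level. Following children along a sequence of levels gives trees of unbounded depth. The structure will be sparse enough that sums over the leaves of these trees can be prescribed independently.

### 5.1 Frames

A *frame* $B$ is a finite structure consisting of:

- a linearly ordered set of *levels*;
- a disjoint set of *points*, each with a level $\operatorname{lev}(x)$;
- directed edges between points, with labels in $\{0,1,2\}\times\{1,\dots,9\}$.

Each edge goes to a strictly higher level. For each point $x$, level $q>\operatorname{lev}(x)$ and label $(c,i)$, there is at most one edge with that label from $x$ to a point of level $q$. Its target is written $g_{c,i}(x,q)$. The frame is *complete* if all these edges exist.

A *subframe* is a subset containing the level of each of its points, with the induced structure. Put
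$$
\delta(S)=|S|-e(S),
$$
where $|S|$ counts both levels and points, and $e(S)$ counts labelled edges. Subframes are closed under union and intersection, and
$$
\delta(S\cup T)+\delta(S\cap T)\le\delta(S)+\delta(T).
$$
For a subframe $A$ of $B$, write $A\le B$ if $\delta(S)>\delta(A)$ for every subframe $S$ with $A\subsetneq S\subseteq B$.

**Lemma 4.**

1. If $A\le B$ and $S$ is a subframe of $B$ with $S\not\subseteq A$, then $\delta(S)>\delta(S\cap A)$.
2. The relation $\le$ is transitive.
3. A closed subframe of a complete frame is complete.
4. Every subframe $S$ of $B$ lies in some $A\le B$ with $\delta(A)\le\delta(S)$.

*Proof.* (1) We have $\delta(S)-\delta(S\cap A)\ge\delta(S\cup A)-\delta(A)>0$.

(2) Let $A\le B\le C$ and $A\subsetneq S\subseteq C$. Then $\delta(S)\ge\delta(S\cap B)\ge\delta(A)$, and at least one inequality is strict.

(3) Let $x$ and $q$ lie in the subframe. If $g_{c,i}(x,q)$ were missing, adding it would add one element and at least one edge. This would not increase $\delta$.

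(4) Among the subframes containing $S$ with least $\delta$, take one that is maximal under inclusion. ∎

The *free completion* $\widehat E$ of a frame $E$ is obtained by visiting the levels $q$ in increasing order. For each point $x$ below $q$, including points already added, and each undefined $g_{c,i}(x,q)$, add a fresh point as its value. No levels are added. Each fresh point has exactly one incoming edge, from its *parent*. No added edge ends in $E$.

Put $\gamma(t)=t\cdot28^t$.

**Lemma 5.** Let $S$ be a subframe of $\widehat E$, and let $r$ be the number of fresh points in $S$ whose parent is outside $S$. Then
$$
\delta(S)=\delta(S\cap E)+r,\qquad |S|\le\gamma(|S\cap E|+r).
$$

*Proof.* Every other fresh point of $S$ contributes one element and one incoming edge. This gives the equality.

For the bound, start with the $t=|S\cap E|+r$ elements just counted, and add the remaining points of $S$ level by level. There are at most $t$ levels. Each level multiplies the size by at most $28$, because a point has at most $27$ children on it. ∎

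Define an increasing computable function $f$ by
$$
f(0)=0,\qquad f(n)=\gamma(2f(n-1)+n).
$$
A frame $B$ is *sparse* if every subframe $S$ satisfies $\delta(S)\ge0$ and $|S|\le f(\delta(S))$. Nonempty subframes then have $\delta\ge1$, so $\varnothing\le B$.

**Example.** Let $E$ consist of a finite chain of levels and one point on the lowest level. By Lemma 5, each subframe $S$ of $\widehat E$ has $\delta(S)=|S\cap E|+r$, and hence $|S|\le\gamma(\delta(S))\le f(\delta(S))$. So $\widehat E$ is complete and sparse.

Now let $B,C$ be complete sparse frames whose intersection $A$ is closed in both. Form $E=B\cup C$ with no additional edges, and with any linear order on the levels extending the two given orders. This is a frame: if $g_{c,i}(x,q)$ is defined in both $B$ and $C$, then $x,q\in A$, and the values agree because $A$ is complete. Call $D=\widehat E$ the *amalgam* of $B$ and $C$.

**Lemma 6.** The amalgam $D$ is sparse, and $B\le D$ and $C\le D$.

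*Proof.* Let $S$ be a subframe of $D$, with $r$ as in Lemma 5. Every edge of $E$ lies in $B$ or in $C$, so
$$
\delta(S)=\delta(S\cap B)+\bigl[\delta(S\cap C)-\delta(S\cap A)\bigr]+r.\tag{2}
$$
By Lemma 4(1), the bracket is nonnegative, and it vanishes only if $S\cap E\subseteq B$.

Suppose both the bracket and $r$ vanish. If $S$ contained a fresh point, one of least level would have both its parent and its level in $B$. This is impossible because $B$ is complete. Hence $S\subseteq B$. We have shown
$$
S\not\subseteq B\ \Longrightarrow\ \delta(S)>\delta(S\cap B).\tag{3}
$$
In particular $B\le D$. The same argument applies to $C$.

For sparsity, we may assume that $S$ lies in neither $B$ nor $C$. Put $n=\delta(S)$. By (3) and its analogue for $C$, both $\delta(S\cap B)$ and $\delta(S\cap C)$ lie between $0$ and $n-1$. Thus $|S\cap E|\le2f(n-1)$. By (2), $r\le n$. Lemma 5 now gives $|S|\le f(n)$. ∎

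### 5.2 Solving equations on one level

Let $D$ be a complete frame, let $Z\le D$, and let $q$ be a level of $D$. A *block* at $q$ is a pair $(x,c)$ with $\operatorname{lev}(x)<q$ and $c\in\{0,1,2\}$. Its nine *entries* are $g_{c,1}(x,q),\dots,g_{c,9}(x,q)$, counted with multiplicity. The block is *external* unless both $x$ and $q$ belong to $Z$.

**Lemma 7.** Prescribe a value in $\{-1,0,1\}$ for each point of $Z$ on level $q$, and a target in $\{-1,0,1\}$ for each external block at $q$. Then the values extend to all points of level $q$, within $\{-1,0,1\}$, so that the entries of each external block sum to its target.

*Proof.* Consider any family of $s\ge1$ external blocks. Let $T$ be the set of their entries outside $Z$. Form a subframe $S$ by adding to $Z$ the level $q$, the set $T$, and the elements $x$ and $\operatorname{lev}(x)$ for each block $(x,c)$ of the family.

Since the blocks are external, $S\ne Z$, and their $9s$ edges lie in $S$ but not in $Z$. Therefore
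$$
1\le\delta(S)-\delta(Z)\le1+|T|+2s-9s,
$$
so $|T|\ge7s$. Suppose that $t$ members of $T$ occur exactly once among the $9s$ entries. Then $t+2(|T|-t)\le9s$, so $t\ge5s$. Hence some block of the family has five *private* entries: points outside $Z$ that occur exactly once in the whole family.

We now show by induction on $s$ that every family can be satisfied. Remove a block with five private entries and satisfy the rest. The other four entries of the removed block have a sum in $[-4,4]$. The five private entries can be reassigned to give any integer sum in $[-5,5]$, without affecting $Z$ or the other blocks. So the target can be met. ∎

### 5.3 Markings

A *route above* a level $p$ is a possibly empty word
$$
w=(c_1,q_1)\cdots(c_n,q_n),\qquad c_j\in\{1,2\},\quad p<q_1<\dots<q_n.
$$
Its *colour* is $\operatorname{col}(w)=c_1\cdots c_n$.

Let $\varphi$ map the points of a complete frame to $\{-1,0,1\}$. Define integers
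$$
N(x,\varepsilon)=\varphi(x),\qquad N(x,(c,q)w)=\sum_{i=1}^9N(g_{c,i}(x,q),w),
$$
where $c\in\{0,1,2\}$, $q>\operatorname{lev}(x)$, and $w$ is a route above $q$.

For $L\subseteq\{1,2\}^*$, call $\varphi$ an *$L$-marking* if:

- **(M1)** $N(x,w)\in\{-1,0,1\}$ for every point $x$ and route $w$ above $\operatorname{lev}(x)$;
- **(M2)** $N(x,(0,q)w)=\mathbf 1_L(\operatorname{col}(w))$ for every point $x$, level $q>\operatorname{lev}(x)$ and route $w$ above $q$.

An $L$-marking restricts to an $L$-marking of any complete subframe, with the same values of $N$.

**Lemma 8.** Let $L\subseteq\{1,2\}^*$ be arbitrary.

1. Every complete sparse frame $D$ has an $L$-marking.
2. If $D$ is the amalgam of $B$ and $C$ over $A$, then $L$-markings of $B$ and $C$ that agree on $A$ have a common extension to an $L$-marking of $D$.

*Proof.* We choose numbers $\nu(y,w)\in\{-1,0,1\}$, for all points $y$ and routes $w$ above $\operatorname{lev}(y)$, such that
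$$
\sum_{i=1}^9\nu(g_{c,i}(x,q),w)=
\begin{cases}
\nu(x,(c,q)w)&\text{if }c\in\{1,2\},\\
\mathbf 1_L(\operatorname{col}(w))&\text{if }c=0.
\end{cases}\tag{4}
$$
Then put $\varphi(y)=\nu(y,\varepsilon)$. Induction on $|w|$ gives $N(y,w)=\nu(y,w)$ for routes $w$, and (M1) and (M2) follow.

We treat the levels $q$ in increasing order. At level $q$, we treat each route $w$ above $q$ separately and choose $\nu(\cdot,w)$ on that level. The right sides of (4) are already known, because $\operatorname{lev}(x)<q$. So (4) gives each block at $q$ a target in $\{-1,0,1\}$.

For part 1, apply Lemma 7 with $Z=\varnothing$.

For part 2, we also prescribe $\nu(y,w)=N_B(y,w)$ whenever $y$ and all levels of $w$ lie in $B$, and similarly for $C$. Where both prescriptions apply, everything lies in the complete frame $A$, so they agree. Equation (4) holds automatically if $x$, $q$ and the levels of $w$ all lie in $B$, or all lie in $C$. There are three cases.

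- *The levels of $w$ are contained in neither $B$ nor $C$.* No value $\nu(\cdot,w)$ is prescribed. Apply Lemma 7 with $Z=\varnothing$.
- *They are contained in exactly one of the two, say $B$.* Values are prescribed exactly on $B$. Apply Lemma 7 with $Z=B$, which is closed by Lemma 6. The blocks that are not external are satisfied automatically.
- *They are contained in $A$.* This includes $w=\varepsilon$. Values are prescribed on $B\cup C$. If a block $(x,c)$ is not satisfied automatically, then $\{x,q\}$ lies in neither $B$ nor $C$. Its entries are therefore nine distinct fresh points that occur in no other block. Give one of them the target value and the others zero. ∎

### 5.4 The limit

Let $\mathcal K_L$ be the class of complete sparse frames equipped with an $L$-marking. The sorts and the marking are given by unary relations. The order, the level function and the edges are given by binary relations.

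Closed subframes of members of $\mathcal K_L$ belong to $\mathcal K_L$, by Lemma 4(3). Condition (K1) follows from the definitions and Lemma 4(2). Condition (K2) follows from Lemmas 6 and 8(2). For (K3), any $n$ elements lie in a subframe with at most $2n$ elements. By Lemma 4(4) and sparsity, they lie in a closed subframe of size at most $f(2n)$.

Lemma 3 gives an oligomorphic structure $\mathbb M_L$, which is effective when $L$ is decidable. In it, $g_{c,i}(x,q)$ is defined for all $q>\operatorname{lev}(x)$, and (M2) holds. By the Example and Lemma 8(1), there are points with arbitrarily long chains of levels above them. Consequently:

> **(R)** For every $\sigma\in\{1,2\}^*$ there are a point $x$, a level $q>\operatorname{lev}(x)$, and a route of colour $\sigma$ above $q$.

We take $\mathbb M=\mathbb M_H$ for the decidable language
$$
H=\{1^e\,2\,1^t:\text{Turing machine number }e\text{ halts on empty input within }t\text{ steps}\}.
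$$

## 6. Proofs of Theorems B and C

**Proof of Theorem B.** Define vectors of $\mathbb F\mathbb M$ by
$$
V(x,\varepsilon)=x,\qquad V(x,(c,q)w)=\sum_{i=1}^9V(g_{c,i}(x,q),w).
$$
Call $V(x,(0,q)w)$, for a route $w$ above $q$, a *tree vector of colour* $\operatorname{col}(w)$. For $K\subseteq\{1,2\}^*$, let $U_K$ be the span of the tree vectors with colour in $K$. Automorphisms preserve the order and the functions $g_{c,i}$, so $U_K$ is invariant.

We claim that a tree vector $V$ of colour $\sigma\notin K$ does not lie in $U_K$. Suppose it is a finite linear combination of tree vectors with colours in $K$. All the points and levels involved lie in a finite closed subframe $B$ of $\mathbb M$, which is complete and sparse.

Discard the marking that $B$ inherits from $\mathbb M$. By Lemma 8(1), the frame $B$ has a $\{\sigma\}$-marking $\psi$. Extend $\psi$ to an $\mathbb F$-linear functional on the span of the points of $B$. By (M2), it takes the value $1$ on $V$ and the value $0$ on every tree vector in the combination. This is a contradiction.

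By (R), tree vectors of every colour exist. Therefore
$$
U_K\subseteq U_{K'}\iff K\subseteq K'.
$$
Since $\{1,2\}^*$ is countably infinite, this is the required embedding. ∎

There is also a transitive counterexample to the question of Camina and Evans. Indeed, $\mathbb F\mathbb M$ is the direct sum of the spaces $\mathbb FO$ over the finitely many orbits $O$, so one of these fails the ascending chain condition.

**Proof of Theorem C.** Let the letters be the points of $\mathbb M$ and the pairs $(c,q)$, where $c\in\{0,1,2\}$ and $q$ is a level. Define a weighted automaton $\mathcal W$ with a single initial state $\iota$, of weight $1$, and states $(\mathsf{start},x)$ and $(\mathsf{run},x)$ for each point $x$. Its transitions are as follows.

- On a point $x$, it goes from $\iota$ to $(\mathsf{start},x)$ with weight $1$.
- On $(0,q)$ with $q>\operatorname{lev}(x)$, it goes from $(\mathsf{start},x)$ to $(\mathsf{run},y)$ with weight $|\{i:g_{0,i}(x,q)=y\}|$.
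- On $(c,q)$ with $c\in\{1,2\}$ and $q>\operatorname{lev}(x)$, it goes from $(\mathsf{run},x)$ to $(\mathsf{run},y)$ with weight $|\{i:g_{c,i}(x,q)=y\}|$.

The final weight of $(\mathsf{run},y)$ is $\varphi(y)$. All other weights are zero. The automaton has one register, and each state has at most nine successors on each letter.

Consider a word $x(0,q)w$, where $q>\operatorname{lev}(x)$ and $w$ is a route above $q$. Its value is
$$
N(x,(0,q)w)=\mathbf 1_H(\operatorname{col}(w)).
$$
All other words have value zero.

Given $e$, let $\mathcal W_e$ be the product of $\mathcal W$ with a deterministic finite automaton checking $\operatorname{col}(w)\in1^e21^*$. By (R), $\mathcal W_e$ is nonzero exactly when $H$ meets $1^e21^*$, that is, when machine $e$ halts. The only values taken are $0$ and $1$, so this holds over every field. ∎

## 7. Guessing: proof of Theorem D

Let $L=\{1,2\}^*\setminus H$. We now use structures with linearly ordered *levels* and a disjoint set of *tokens*. Each token $x$ describes an automaton on the levels, through relations
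$$
I(x,p),\qquad F(x,p),\qquad T_c(x,p,q)\quad(c\in\{1,2\},\ p<q).
$$
A *path* is a word $p_0(c_1,p_1)\cdots(c_n,p_n)$ with $n\ge0$ and $p_0<\dots<p_n$. Its colour is $c_1\cdots c_n$. A token $x$ *accepts* the path if $I(x,p_0)$, $F(x,p_n)$ and all $T_{c_j}(x,p_{j-1},p_j)$ hold.

A *separator* for distinct tokens $x,y$ is a set of levels that:

- contains their common initial levels;
- is closed under their common labelled transitions;
- contains none of their common final levels.

A separator exists exactly when $x$ and $y$ accept no common path. In that case one can take the levels reachable from common initial levels by common transitions.

Add a ternary relation $R$ between two distinct tokens and a level. Let $\mathcal K'$ consist of the finite structures in which:

1. $R(x,y,\cdot)$ is a separator for all distinct tokens $x,y$;
2. every path with colour in $L$ is accepted by some token.

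For an induced substructure $A$ of $B\in\mathcal K'$, write $A\le B$ if no token outside $A$ accepts a path whose levels all lie in $A$. Such an $A$ belongs to $\mathcal K'$.

Condition (K1) is immediate. For (K3), there are at most $3^n$ paths on $n$ levels, and each is accepted by at most one token. Adding these tokens to a set makes it closed, so $h(n)=n+3^n$ works.

For (K2), let $A=B\cap C$ be closed in $B$ and $C$. Take $B\cup C$ with the union of the relations, and extend the order to a linear order. A path accepted by a token of $C\setminus A$ lies in $C$ but not in $A$. Hence it does not lie in $B$. The symmetric statement also holds. We check separators for each kind of pair.

- For two tokens of $A$, the separators in $B$ and $C$ agree on $A$. Each common transition lies in $B$ or in $C$, so their union is a separator.
- For two tokens of $B$ that are not both in $A$, all common initial levels, final levels and transitions lie in $B$. The old separator still works. The same holds for $C$.
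- A token of $B\setminus A$ and a token of $C\setminus A$ accept no common path, by the observation above. Choose a separator for them.

Next, for each path $\pi$ with colour in $L$ that is not yet accepted, add a token $x_\pi$. Give it only the initial level, transitions and final level of $\pi$. It accepts exactly $\pi$, so it shares no path with another token, and we can choose all the missing separators. Such a $\pi$ lies in neither $B$ nor $C$, since both satisfy condition 2. So $B$ and $C$ are closed in the resulting member of $\mathcal K'$. This proves (K2).

Lemma 3 gives an effective structure $\mathbb M'$. In it, each path is accepted by at most one token, and each path with colour in $L$ is accepted by exactly one.

For each $\sigma\notin L$, some path of colour $\sigma$ is accepted by no token. To see this, take $|\sigma|+1$ levels, add a token $x_\pi$ for each path $\pi$ on them with colour in $L$, and choose separators. In this member of $\mathcal K'$, the path of colour $\sigma$ is not accepted. It remains unaccepted in a closed copy inside $\mathbb M'$.

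Let $\mathcal U$ be the automaton that reads $p_0$, guesses a token $x$, and checks that $x$ accepts the input path. It stores $x$ and the current level, and it is unambiguous. Let $D_e$ be the set of paths with colour in $1^e21^*$. By the last two paragraphs,
$$
D_e\subseteq L(\mathcal U)\iff1^e21^*\subseteq L\iff\text{machine }e\text{ does not halt}.
$$

Both $D_e$ and its complement are recognized by deterministic automata storing only the current level. Restrict $\mathcal U$ to $D_e$ using its finite control, and take the disjoint union with the automaton for the complement. The result is an unambiguous two-register automaton that is universal exactly when machine $e$ does not halt. ∎

## 8. Scope and remaining questions

Over $(\mathbb N,=)$ and $(\mathbb Q,<)$, the algorithms of [6] remain faster than ours and allow guessing. The gain in Theorem A is that it holds over every effective structure.

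Theorem B does not settle whether every structure that is homogeneous in a finite relational signature has the finite length property [7, 9].

Theorem C concerns weighted orbit-finite automata as defined in [6]. Its automata store values computed from the register and the input. It leaves open the subclass whose updates only copy values. Similarly, the tokens guessed in Theorem D never occur in the input, and the case in which every guessed value must eventually be read remains open.
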